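# Dunkl translations are uniformly bounded on $L^p$ for every finite reflection group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite reflection group and every nonnegative multiplicity, we prove that the Dunkl kernel has a product formula with signed measures of uniformly bounded total variation. Hence Dunkl translations are uniformly bounded on $L^p$ for $1\le p\le\infty$, and Young's inequality holds for Dunkl convolution. The supports of the measures satisfy Weyl's eigenvalue inequalities and, for Weyl groups, lie in the Horn polytopes. The main tool is a frequency-localized Sonine formula. We also disprove the conjecture of Rösler and Voit on positive Sonine formulas in type $A$.

## 1. Introduction

Let $R$ be a reduced root system in an $n$-dimensional Euclidean space $\mathfrak a$. It need not be crystallographic or span $\mathfrak a$. We normalize the roots to have length one and write $\alpha(x)=\langle\alpha,x\rangle$. Let $W$ be the reflection group, $k\ge0$ a $W$-invariant multiplicity, and $\gamma=\sum_{\alpha\in R_+}k_\alpha$. The Dunkl operators are
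$$T_uf=\partial_uf+\sum_{\alpha\in R_+}k_\alpha\,\alpha(u)\,\frac{f-f\circ\sigma_\alpha}{\alpha}.$$
Let $E_k$ be the Dunkl kernel, and put $e_x(\lambda)=E_k(x,i\lambda)$. The Dunkl transform is
$$\hat f(\lambda)=\int f(z)e_{-z}(\lambda)\,dm(z),\qquad dm(z)=c_k^{-1}\prod_{\alpha\in R_+}|\alpha(z)|^{2k_\alpha}\,dz,$$
where $c_k$ is chosen to make it unitary on $L^2(m)$. The Dunkl translation $\tau_x$ and the distribution $\mu_{x,y}$ are defined on Schwartz functions by
$$\tau_xf(y)=\langle\mu_{x,y},f\rangle=\int\hat f\,e_x\,e_y\,dm. \tag{1}$$
For $k=0$ this is $f(x+y)$.

The operator $\tau_x$ is a contraction on $L^2(m)$. It has been a basic open problem of Dunkl analysis whether $\tau_x$ is bounded on $L^p(m)$ for $p\ne2$, and whether $\mu_{x,y}$ is a measure. See [TX, DH], and [HM] for a statement of the $L^p$ problem from October 2026.

### Previous results

- For $W=\mathbb Z_2^n$ the answer is affirmative, by Rösler's explicit rank-one formula [R1].
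- For general $W$, translation is positive on *radial* functions [R3]. Their $L^p$ bounds are due to Thangavelu–Xu [TX] and Gorbachev–Ivanov–Tikhonov [GIT].
- Dziubański and Hejna [DH] proved $\sup_x\|\tau_xf\|_1<\infty$ for $f$ with enough smoothness and decay.
- Trimèche [Tr] showed that $\mu_{x,y}$ has compact support. Amri, Anker and Sifi [AAS] located the support in a spherical shell and, for Weyl groups, obtained dominance inequalities. A further support theorem is in [DH].
- For the symmetrized kernel $J_k$, positive product formulas are known in special cases: multiplicities coming from symmetric spaces, three continuous series of type $B$ [R4], and $k=1$ [BBO]. See [RV2].

### New results

**Theorem A.** *There is a constant $C=C(R,k)$ such that, for all $x,y\in\mathfrak a$, the distribution $\mu_{x,y}$ is a compactly supported real measure of total variation $\|\mu_{x,y}\|\le C$. It satisfies*
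$$E_k(x,\lambda)E_k(y,\lambda)=\int E_k(z,\lambda)\,d\mu_{x,y}(z)\qquad(\lambda\in\mathfrak a_{\mathbb C}). \tag{2}$$
*If $R$ spans $\mathfrak a$, $k>0$, and $x,y$ are regular, then $\mu_{x,y}$ is absolutely continuous.*

The proof requires precise information about supports. For a finite set $O\subset\mathfrak a$, put
$$N_O(x;s)=\#\{v\in O:\langle v,x\rangle>s\}.$$
If $\mathfrak a$ is the Lie algebra of a maximal torus of a compact connected Lie group $U$, put
$$H_U=\{(x,y,z)\in\mathfrak a^3: z\in \operatorname{Ad}(U)x+\operatorname{Ad}(U)y\}.$$

**Theorem B.** *Let $z\in\operatorname{supp}\mu_{x,y}$.*

1. *For every finite $W$-invariant set $O\subset\mathfrak a$ and all $s,t\in\mathbb R$,*
$$N_O(z;s+t)\le N_O(x;s)+N_O(y;t). \tag{3}$$
2. *If $W$ is the Weyl group of $U$, then $(x,y,z)\in H_U$.*

**Corollary C.** *For every $R$ and every $k\ge0$, the following hold.*

1. *$\|\tau_xf\|_p\le C^{|1-2/p|}\|f\|_p$ for all $x\in\mathfrak a$ and $1\le p\le\infty$.*
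2. *Dunkl convolution satisfies $\|f*g\|_r\le C\|f\|_p\|g\|_q$ whenever $p,q,r\in[1,\infty]$ and $1+1/r=1/p+1/q$. In particular, $L^1(m)$ is a commutative Banach algebra under an equivalent norm.*
3. *The Bessel function $J_k$ has a product formula with uniformly bounded real measures whose supports satisfy Theorem B.*
4. *The Hörmander multiplier theorem of [DH], proved there for Sobolev smoothness $s>n+2\gamma$, holds for $s>(n+2\gamma)/2$.*

In type $A$, part 3 shows that the $\beta$-deformed sum of two Hermitian spectra (see [GM]; here $\beta=2k$) is a finite signed measure on the classical Horn polytope, for every $\beta>0$. The measures $\mu_{x,y}$ are signed already in rank one [R1]. Their symmetrizations are conjectured to be positive [R3], and we do not prove that conjecture.

### Method

A Sonine formula expresses one Dunkl kernel as an integral of another. Rösler and Voit [RV1] showed in type $B$ that such formulas can fail, even with complex measures. Section 8 shows that positivity fails in type $A$ too.

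There is, however, always a *local* Sonine formula. Near a nonzero frequency, the kernel of $R$ is a superposition of kernels of the parabolic subsystem orthogonal to that frequency, with a rapidly decreasing density (Section 3). By induction on $R$, this controls each dyadic piece of $\mu_{x,y}$ up to a ratio of weights, and (3) bounds that ratio (Section 4). The same estimate gives analyticity away from the supports for smaller root systems, which yields Theorem B (Section 5). Finally, the dyadic pieces can be summed because, away from boundedly many scales, either the ratio of weights is small or the support is thin (Section 6).

Induction over parabolic subsystems is also used in Langen's pointwise estimates [La]. Our localization is an analytic relative of the restriction functors of [BE]. The Cauchy–Schwarz step in Lemma 1 follows [DH]. The cutoffs are those of Ehrenpreis, and the analyticity argument is of the classical Bernstein type.

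## 2. Preliminaries and the induction

Put $d(x,\xi)=\min_{w\in W}|wx-\xi|$. For a symmetric subset $A=-A$ of $R$, put
$$\rho_A(x)=\prod_{\alpha\in A\cap R_+}(1+|\alpha(x)|)^{k_\alpha}.$$
Then $dm\le C\rho_R^2\,dx$, and
$$\rho_A(x)\le(1+|x-\xi|)^\gamma\rho_A(\xi),\qquad \rho_R(x)\le(1+d(x,\xi))^\gamma\rho_R(\xi). \tag{4}$$

We use the following known facts.

**(F1)** [dJ, R2, RV2] The kernel $E_k$ is entire and symmetric, and $T_ue_x=i\langle x,u\rangle e_x$. For real $x,\lambda,t$ we have $e_{wx}(w\lambda)=e_x(\lambda)$, $e_{tx}(\lambda)=e_x(t\lambda)$ and $\overline{e_x}=e_{-x}$. For real $\lambda$ and complex $x$,
$$|e_x(\lambda)|\le\exp(|\lambda|\,|\operatorname{Im}x|).$$
The $T_u$ are skew-symmetric with respect to $m$. The Dunkl transform is an automorphism of the Schwartz space, with inverse $f(z)=\int\hat fe_z\,dm$.

**(F2)** [DH, (3.6)] For each $r>0$,
$$\int_{|\lambda|\le r}|e_x(\lambda)|^2\,dm(\lambda)\le C_r\,\rho_R(x)^{-2}\qquad(x\in\mathfrak a).$$
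This is a consequence of the heat kernel bound of [ADH] and the relation $m(B(x,1))\asymp\rho_R(x)^2$.

**(F3)** [AAS, Theorem 5.1] If $z\in\operatorname{supp}\mu_{x,y}$, then $\big||x|-|y|\big|\le|z|\le|x|+|y|$.

**(F4)** [BS, KLM] If $\overline{\mathfrak a_+}$ is a closed Weyl chamber of $U$, then $H_U\cap\overline{\mathfrak a_+}^{\,3}$ is a closed convex cone.

Let $S\subset\mathfrak a^3$ be the closure of $\{(x,y,z):z\in\operatorname{supp}\mu_{x,y}\}$. It is a cone, and the inequalities in (F3) hold on it. The conditions in Theorem B are closed, so that theorem is equivalently a statement about $S$.

The distribution $\mu_{x,y}$ is real, by the substitution $\lambda\mapsto-\lambda$ in (1). If it is a measure, then (1) and Dunkl inversion give $\int e_z\,d\mu_{x,y}(z)=e_xe_y$. Analytic continuation then gives (2). So for Theorem A it suffices to prove the uniform bound and the absolute continuity.

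**We prove Theorems A and B together, by induction on $|R|$, for all ambient spaces and all $k\ge0$.** If $R=\emptyset$, then $\mu_{x,y}=\delta_{x+y}$ and both are clear.

In the inductive step we may assume that $R$ spans $\mathfrak a$. Indeed, write $\mathfrak a=\mathfrak a_0\oplus\operatorname{span}R$ orthogonally. Then $\mu_{x,y}=\delta_{x_0+y_0}\otimes\mu_{x_1,y_1}$. Inequality (3) is additive over the orbits in $O$, and on a single orbit the $\mathfrak a_0$-components only shift $s$, $t$ and $s+t$ compatibly. In part 2 of Theorem B, $\mathfrak a_0$ is the centre of the Lie algebra and splits off.

From now through Section 6, $R$ is nonempty and spans $\mathfrak a$. Let
$$\mathcal L=\{R\cap v^\perp: v\in\mathfrak a\setminus\{0\}\}$$
be the finite set of proper parabolic subsystems. We regard $L\in\mathcal L$ as a root system in $\mathfrak a$ with multiplicity $k|_L$, and denote its objects by $W_L$, $T^L$, $e^L$, $m_L$, $\mu^L$ and $S_L$. Both theorems hold for $L$ by induction. The distance $d$ always refers to $W$. The open, $W_L$-invariant sets
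$$\Omega_L=\{\lambda:\alpha(\lambda)\ne0\text{ for all }\alpha\in R\setminus L\}$$
cover $\mathfrak a\setminus\{0\}$.

## 3. A local Sonine formula

Write $\|\nabla^j\chi\|_\infty$ for the supremum of all $j$-fold derivatives of $\chi$ in unit directions. Call a sequence $(\chi_M)_{M\ge1}$ of real smooth functions *admissible in* an open set $\Omega$ if the supports lie in a fixed compact subset of $\Omega$ and
$$\|\nabla^j\chi_M\|_\infty\le C(CM)^j\qquad(0\le j\le M).$$
Constants are independent of $M$ throughout.

For any compact subset of $\Omega$ there is an admissible sequence equal to one on it: convolve the indicator of a neighbourhood with $M$ mollifiers of width proportional to $1/M$ [H, §1.4]. By Leibniz's rule, admissibility is preserved by products, and by multiplication by a function that is real analytic on $\Omega$.

For $L\in\mathcal L$ and $\chi\in C_c^\infty(\Omega_L)$, define
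$$G_\chi(x,\xi)=\int\chi\,e_x\,e^L_{-\xi}\,dm_L .$$
This is a Schwartz function of $\xi$. Inversion gives the local Sonine formula
$$\chi(\lambda)e_x(\lambda)=\int G_\chi(x,\xi)\,e^L_\xi(\lambda)\,dm_L(\xi). \tag{5}$$

**Lemma 1.** *If $(\chi_M)$ is admissible in $\Omega_L$, then for all $x,\xi\in\mathfrak a$,*
$$|G_{\chi_M}(x,\xi)|\le\frac{C^M}{\rho_R(x)\rho_L(\xi)}\Big(1+\frac{d(x,\xi)}M\Big)^{-M}.$$

*Proof.* Choose a compact $W_L$-invariant set $Q\subset\Omega_L$ containing all the supports. Choose $r>0$ with $|\alpha|\ge r$ on $Q$ for all $\alpha\in R\setminus L$. On $Q$ the measures $m$ and $m_L$ are comparable. For any smooth $\chi$ supported in $Q$, Cauchy–Schwarz and (F2), applied to both $R$ and $L$, give
$$|G_\chi(x,\xi)|\le\frac{C_0\|\chi\|_\infty}{\rho_R(x)\rho_L(\xi)}. \tag{6}$$

Put $D_\alpha\chi=(\chi-\chi\circ\sigma_\alpha)/\alpha$. From $T_ue_x=i\langle x,u\rangle e_x$ and $e_x\circ\sigma_\alpha=e_{\sigma_\alpha x}$ we obtain
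$$\begin{aligned}
(T^L_u-i\langle x,u\rangle)(\chi e_x)={}&(\partial_u\chi)e_x+\sum_{\alpha\in L\cap R_+}k_\alpha\alpha(u)(D_\alpha\chi)e_{\sigma_\alpha x}\\
&-\sum_{\alpha\in R_+\setminus L}k_\alpha\alpha(u)\frac{\chi}{\alpha}\,(e_x-e_{\sigma_\alpha x}).
\end{aligned}$$
Integrate against $e^L_{-\xi}\,dm_L$. By skew-symmetry,
$$\begin{aligned}
i\langle\xi-x,u\rangle G_\chi(x,\xi)={}&G_{\partial_u\chi}(x,\xi)+\sum_{\alpha\in L\cap R_+}k_\alpha\alpha(u)G_{D_\alpha\chi}(\sigma_\alpha x,\xi)\\
&-\sum_{\alpha\in R_+\setminus L}k_\alpha\alpha(u)\big(G_{\chi/\alpha}(x,\xi)-G_{\chi/\alpha}(\sigma_\alpha x,\xi)\big).
\end{aligned}\tag{7}$$
All cutoffs on the right are smooth and supported in $Q$.

Let $B=B_0M$ and $\|\chi\|_{(l)}=\max_{j\le l}B^{-j}\|\nabla^j\chi\|_\infty$. Take $B_0\ge2/r$ so large that $\|\chi_M\|_{(M)}$ is bounded in $M$. For $|u|=1$ and $1\le l\le M$, each cutoff $\chi'$ on the right of (7) satisfies
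$$\|\chi'\|_{(l-1)}\le2B\|\chi\|_{(l)}. \tag{8}$$
This is clear for $\partial_u\chi$. For $D_\alpha\chi$ it follows from
$$D_\alpha\chi(\lambda)=2\int_0^1(\partial_\alpha\chi)(\lambda-2t\alpha(\lambda)\alpha)\,dt,$$
since the linear substitutions are contractions. For $\chi/\alpha$ and $j\le l$, Leibniz's rule gives
$$\|\nabla^j(\chi/\alpha)\|_\infty\le\|\chi\|_{(l)}\sum_{i=0}^j\binom ji\,i!\,r^{-i-1}B^{j-i}\le\frac2rB^j\|\chi\|_{(l)}.$$

In (7), choose $u$ parallel to $\xi-x$. We have $d(x,\xi)\le|\xi-x|$, and both $d(x,\xi)$ and $\rho_R(x)$ are $W$-invariant in $x$. Starting from (6) and using (8), induction on $l$ therefore gives
$$d(x,\xi)^l\,|G_\chi(x,\xi)|\le\frac{C_0\big(2(1+2\gamma)B\big)^l\|\chi\|_{(l)}}{\rho_R(x)\rho_L(\xi)}\qquad(0\le l\le M).$$
The cases $l=0$ and $l=M$ together prove the lemma. ∎

Put
$$p_M(x,\xi)=\big(1+d(x,\xi)/M\big)^{\gamma-M}.$$
Since $\rho_R=\rho_L\rho_{R\setminus L}$ and $(1+d)^\gamma\le M^\gamma(1+d/M)^\gamma$, Lemma 1 and (4) give
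$$\rho_L(\xi)^2|G_{\chi_M}(x,\xi)|\le C^M\frac{p_M(x,\xi)}{\rho_{R\setminus L}(\xi)},\qquad
\rho_R(z)^2|G_{\chi_M}(z,\zeta)|\le C^Mp_M(z,\zeta)\,\rho_{R\setminus L}(\zeta). \tag{9}$$

## 4. One frequency band

Fix an admissible sequence $(\phi_M)$ equal to one on $\{|\lambda|\le1\}$ and supported in $\{|\lambda|\le2\}$. Put $\psi_M(\lambda)=\phi_M(\lambda)-\phi_M(2\lambda)$, and define
$$K_M(x,y,z)=\int\psi_M\,e_xe_ye_{-z}\,dm,\qquad
\theta_L(\xi,\eta,\zeta)=\frac{\rho_{R\setminus L}(\zeta)}{\rho_{R\setminus L}(\xi)\,\rho_{R\setminus L}(\eta)}.$$

**Proposition 2.** *For all $x,y,z\in\mathfrak a$,*
$$\rho_R(z)^2|K_M(x,y,z)|\le C^M\sum_{L\in\mathcal L}\iiint\theta_L(\xi,\eta,\zeta)\,p_M(x,\xi)p_M(y,\eta)p_M(z,\zeta)\,d|\mu^L_{\xi,\eta}|(\zeta)\,d\xi\,d\eta .$$

*Proof.* By (1) and the inductive bound, $\mu^L_{\xi,\eta}$ is weak-star continuous in $(\xi,\eta)$. The inner integral is therefore lower semicontinuous, and in particular measurable.

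Enumerate $\mathcal L$ as $L_1,L_2,\dots$, and cover $\{1/2\le|\lambda|\le2\}$ by compact sets $Q_i\subset\Omega_{L_i}$. Take sequences $\chi_{i,M}$, admissible in $\Omega_{L_i}$ and equal to one on $Q_i$. Then
$$\psi_M=\sum_i\psi_M\,\chi_{i,M}\prod_{j<i}(1-\chi_{j,M}),$$
and the $i$-th summand is admissible in $\Omega_{L_i}$.

Consider one summand $\psi$, with subsystem $L$, and suppress the index $M$. Choose $\chi$ admissible in $\Omega_L$ and equal to one on the support of $\psi$. The density $q=dm/dm_L$ is real analytic on $\Omega_L$, so $q\psi$ is admissible. Insert (5) for $\chi e_x$ and $\chi e_y$, and apply the product formula for $L$:
$$\int\psi\,e_xe_ye_{-z}\,dm=\iiint G_\chi(x,\xi)\,G_\chi(y,\eta)\,\overline{G_{q\psi}(z,\zeta)}\,d\mu^L_{\xi,\eta}(\zeta)\,dm_L(\xi)\,dm_L(\eta).$$
Fubini's theorem applies because $G_\chi(x,\cdot)$ and $G_\chi(y,\cdot)$ are Schwartz functions and the measures $\mu^L_{\xi,\eta}$ are uniformly bounded. Now use $dm_L\le C\rho_L^2\,d\xi$ and (9). ∎

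Next we bound $\theta_L$. Part (i) below is an analogue of Rotfel'd's determinant inequality. Put $\kappa=\min_{\alpha\in R}k_\alpha$.

**Lemma 3.** *Let $L\in\mathcal L$, $A=R\setminus L$ and $(\xi,\eta,\zeta)\in S_L$.*

(i) *We have $\theta_L(\xi,\eta,\zeta)\le2^\gamma$.*

(ii) *Let $a,b\in\mathfrak a$, $h=|\xi-a|+|\eta-b|$ and $r>0$. Suppose that each of the numbers $|\alpha(a)|,|\alpha(b)|$, $\alpha\in A$, is zero or at least $r$, and that*
$$N_A(\zeta;h)<N_A(a;0)+N_A(b;0). \tag{10}$$
*Then $\theta_L(\xi,\eta,\zeta)\le2^\gamma(1+h)^{3\gamma}r^{-\kappa}$.*

*Proof.* Let $\nu(x;t)$ be the sum of $k_\alpha$ over those $\alpha\in A$ with $\alpha(x)>t$. Then
$$\log\rho_A(x)=\int_0^\infty\nu(x;t)\,\frac{dt}{1+t}.$$
Take any $a,b$, and define $h$ as in (ii). Each level set $O$ of $k$ in $A$ is $W_L$-invariant. By (3) for $L$,
$$N_O(\zeta;2t+h)\le N_O(\xi;t+|\xi-a|)+N_O(\eta;t+|\eta-b|)\le N_O(a;t)+N_O(b;t). \tag{11}$$
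Summing with the weights $k$ gives
$$\nu(\zeta;2t+h)\le\nu(a;t)+\nu(b;t). \tag{12}$$
On the other hand, $1+s\le(2+2h)\big(1+(s-h)_+/2\big)$ for $s\ge0$, so
$$\int_0^\infty\nu(\zeta;2t+h)\,\frac{dt}{1+t}\ge\log\rho_A(\zeta)-\gamma\log(2+2h).$$
Taking $a=\xi$ and $b=\eta$ and integrating (12) proves (i).

Under the assumptions of (ii), $N_A(a;t)$ and $N_A(b;t)$ are constant for $0\le t<r$. For each such $t$, (10) shows that the two ends of (11) differ for at least one level set. We may therefore subtract $\kappa$ from the right side of (12) on $[0,r)$. Integration gives
$$\rho_A(\zeta)\le(2+2h)^\gamma(1+r)^{-\kappa}\rho_A(a)\rho_A(b),$$
and (4) finishes the proof. ∎

## 5. Proof of Theorem B

Define a distribution $K$ on $\mathfrak a^3$ by
$$\langle K,\varphi\rangle=\iint\langle\mu_{x,y},\varphi(x,y,\cdot)\rangle\,dm(x)\,dm(y).$$
Its support is $S$, because $\tau_xf(y)$ is continuous in $(x,y)$ and $m$ has full support. Let $W^3$ act on $\mathfrak a^3$ componentwise, and consider the closed cone
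$$\Sigma=\bigcup_{L\in\mathcal L}W^3\cdot S_L .$$

**Proposition 4.** *On $\mathfrak a^3\setminus\Sigma$, the distribution $K$ has a continuous density with respect to $m^{\otimes3}$. This density is real analytic along every line segment in $\mathfrak a^3\setminus\Sigma$.*

*Proof.* Fix an integer $M_0\ge2(n+2\gamma+1)$, and let $M\ge M_0$. For $P=(x,y,z)$ and $(\xi,\eta,\zeta)\in S_L$,
$$\operatorname{dist}(P,\Sigma)\le d(x,\xi)+d(y,\eta)+d(z,\zeta).$$
Also $p_M\le(1+d/M)^{-M/2}(1+d/M)^{-n-1}$, and the last factor has Lebesgue integral at most $CM^n$. Proposition 2, Lemma 3(i) and the bound on $\mu^L$ thus give
$$|K_M(P)|\le C^M\big(1+\operatorname{dist}(P,\Sigma)/M\big)^{-M/2}. \tag{13}$$

Put
$$F_{M,\Lambda}(P)=\int\phi_M(\lambda/\Lambda)\,e_x(\lambda)e_y(\lambda)e_{-z}(\lambda)\,dm(\lambda).$$
For fixed $M$, $F_{M,\Lambda}\,m^{\otimes3}\to K$ in distributions as $\Lambda\to\infty$. Scaling gives
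$$F_{M,\Lambda}(P)-F_{M,\Lambda/2}(P)=\Lambda^{n+2\gamma}K_M(\Lambda P).$$
Let $\mathcal B$ be a closed ball at distance $r>0$ from $\Sigma$. Apply (13) with $\Lambda=2^l\Lambda_0M$, $l\ge1$, where $\Lambda_0$ is a large constant depending on $r$. On $\mathcal B$, the sum of the suprema of these differences is at most
$$\sum_{l\ge1}(2^l\Lambda_0M)^{n+2\gamma}C^M(2^l\Lambda_0r)^{-M/2}\le(\Lambda_0M)^{n+2\gamma}C^M(\Lambda_0r)^{-M/2}\le C'\exp(-M).$$
So $K$ has a continuous density $\widetilde K$ in the interior of $\mathcal B$. This density is unique, hence independent of $M$. The functions $F_M=F_{M,\Lambda_0M}$ satisfy
$$|\widetilde K-F_M|\le C'\exp(-M)$$
there. By (F1), $F_M$ is entire and
$$|F_M(P)|\le CM^{n+2\gamma}\exp(CM|\operatorname{Im}P|).$$

Let $P_0+[-1,1]P_1$ be a segment in the interior of $\mathcal B$. The entire function $f_M(t)=(F_{M+1}-F_M)(P_0+tP_1)$ is $O(\exp(-M))$ on $[-1,1]$ and $O(\exp(CM))$ on the unit disc. Apply the two-constants theorem in the upper and lower half-discs. The harmonic measure of the diameter tends to one as $t\to0$. Hence $f_M=O(\exp(-M/2))$ on a complex neighbourhood of $0$ that does not depend on $M$. The series $\sum_M f_M$ converges uniformly there, so $\widetilde K(P_0+tP_1)$ is analytic at $t=0$. ∎

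If $\widetilde K$ vanishes near one point of an open ball in $\mathfrak a^3\setminus\Sigma$, it vanishes on every chord through that point, hence on the ball. Therefore **a connected component of $\mathfrak a^3\setminus\Sigma$ that contains a point outside $S$ is disjoint from $S$.**

**Lemma 5.** *Let $\Phi(x,y,z)=\Phi_1(x)+\Phi_2(y)+\Phi_3(z)$, where the $\Phi_i$ are real and positively homogeneous of degree one. If $\Phi\ge0$ on $\Sigma$, then $\Phi\ge0$ on $S$.*

*Proof.* Suppose $\Phi(x,y,z)<0$. Then one summand is negative, say $\Phi_1(x)<0$; the other cases are identical. In particular $x\ne0$. The function $\Phi$ is negative on the ray $\{(tx,y,z):t\ge1\}$, so this ray avoids $\Sigma$. For large $t$ it lies outside $S$, by (F3). Hence the whole ray lies outside $S$. ∎

*Proof of Theorem B.* For part 1, let $\ell_1(x)\ge\dots\ge\ell_{|O|}(x)$ be the numbers $\langle v,x\rangle$, $v\in O$, in decreasing order. The inequalities (3), for all $s,t$, are equivalent to Weyl's inequalities
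$$\ell_{i+1}(x)+\ell_{j+1}(y)-\ell_{i+j+1}(z)\ge0\qquad(i,j\ge0,\ i+j<|O|).$$
They hold on every $S_L$ by induction, since $O$ is $W_L$-invariant. The $\ell_i$ are $W$-invariant, so the inequalities hold on $\Sigma$. By Lemma 5 they hold on $S$.

For part 2, let $L=R\cap v^\perp$. The centralizer $U_L$ of $v$ in $U$ is compact and connected, with Weyl group $W_L$. By induction $S_L\subset H_{U_L}\subset H_U$. Since $H_U$ is $W^3$-invariant, $\Sigma\subset H_U$. By (F4), $H_U$ is defined by inequalities of the form
$$\langle v_1,x_+\rangle+\langle v_2,y_+\rangle+\langle v_3,z_+\rangle\ge0,$$
where $x_+$ is the dominant point of $Wx$. Lemma 5 applies to each of them. ∎

## 6. Proof of Theorem A

If $k$ vanishes on some roots, we discard those roots and apply the inductive hypothesis. If $R$ is reducible, $\mu_{x,y}$ is a tensor product of the measures for smaller root systems. So assume that **$R$ is irreducible and $\kappa>0$.**

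Proposition 2 and Lemma 3(i) bound every dyadic piece of $\mu_{x,y}$ in $L^1(m)$ by a constant. The following dichotomy supplies the gain needed to sum the pieces.

**Proposition 6.** *For all $x',y'\in\mathfrak a$, at least one of the following holds.*

(a) *There is a union $Z$ of at most $|W|$ affine hyperplanes such that*
$$\operatorname{dist}(z,Z)\le|x-x'|+|y-y'|\qquad\text{for all }(x,y,z)\in S.$$

(b) *Inequality (10) holds for all $L\in\mathcal L$, $a\in Wx'$, $b\in Wy'$ and $(\xi,\eta,\zeta)\in S_L$, with $A=R\setminus L$ and $h=|\xi-a|+|\eta-b|$.*

*If $x'$ and $y'$ are regular, then (b) holds.*

*Proof.* The left side of (10) is always at most $|A|/2$. For regular $x',y'$ the right side is $|A|>0$. This proves the last assertion.

**Weyl groups.** Let $W$ be the Weyl group of a compact simple group $U$. Give its Lie algebra $\mathfrak u$ the invariant inner product extending that of $\mathfrak a$. Write $\mathcal O_x$ for the adjoint orbit of $x$.

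We need the following Lipschitz property, which holds for $U$ and for each $U_L$:

(∗) If $(x,y,z)\in H_U$ and $a,b\in\mathfrak a$, there is $c$ with $(a,b,c)\in H_U$ and $|z-c|\le|x-a|+|y-b|$.

To see this, write $z=\operatorname{Ad}(g_1)x+\operatorname{Ad}(g_2)y$. In the orbit of $\operatorname{Ad}(g_1)a+\operatorname{Ad}(g_2)b$, take a point nearest to $z$. It commutes with $z$, so the centralizer of $z$ conjugates it to a point $c\in\mathfrak a$ at the same distance from $z$.

Suppose (b) fails for some $L=R\cap v^\perp$, $a$, $b$ and $(\xi,\eta,\zeta)$. By Theorem B for $L$ and (∗), there is $c\in\mathfrak a$ with $|c-\zeta|\le h$ and
$$c=X+Y,\qquad X\in\operatorname{Ad}(U_L)a,\quad Y\in\operatorname{Ad}(U_L)b.$$
Then
$$N_A(c;0)\ge N_A(\zeta;h)\ge N_A(a;0)+N_A(b;0). \tag{14}$$
Let $\mathfrak q=\mathfrak u_L^\perp$. On $\mathfrak q$, the ranks of $\operatorname{ad}X$, $\operatorname{ad}Y$ and $\operatorname{ad}c$ are $2N_A(a;0)$, $2N_A(b;0)$ and $2N_A(c;0)$, respectively. Consider the linear map
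$$\mathfrak q\longrightarrow[\mathfrak q,X]\times[\mathfrak q,Y],\qquad \Xi\longmapsto([\Xi,X],[\Xi,Y]).$$
Adding its two components gives $-\operatorname{ad}c$, so its rank is at least $2N_A(c;0)$. By (14) it is surjective. It follows that
$$U\times U_L\times U_L\longrightarrow\mathcal O_a\times\mathcal O_b,\qquad(g,g_1,g_2)\longmapsto(\operatorname{Ad}(gg_1)X,\operatorname{Ad}(gg_2)Y)$$
is a submersion at the identity. Its image therefore contains a nonempty open set.

The $W$-invariant polynomial
$$P(z)=\prod_{w\in W}\big(\langle wz,v\rangle-\langle a+b,v\rangle\big)$$
extends to an invariant polynomial on $\mathfrak u$, by Chevalley's theorem. Since $U_L$ fixes $v$, every element of $\operatorname{Ad}(U_L)X+\operatorname{Ad}(U_L)Y$ is $U_L$-conjugate to some $z\in\mathfrak a$ with $\langle z,v\rangle=\langle a+b,v\rangle$. Thus $(X',Y')\mapsto P(X'+Y')$ vanishes on an open subset of the connected analytic manifold $\mathcal O_a\times\mathcal O_b=\mathcal O_{x'}\times\mathcal O_{y'}$. It therefore vanishes identically.

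So $(x',y',z')\in H_U$ implies $z'\in Z:=\{z\in\mathfrak a:P(z)=0\}$. Theorem B for $R$ and (∗) now give (a).

**The remaining groups.** These are $H_3$, $H_4$, and $I_2(m)$ with $m=5$ or $m\ge7$. We claim that, for $a\ne0$, fewer than half of the roots in $A=R\setminus L$ vanish at $a$. Count positive roots, noting that $R\cap a^\perp$ is a proper parabolic subsystem.

- In $I_2(m)$, the set $A$ has at least four positive roots, and at most one vanishes at $a$.
- In $H_4$, there are 60 positive roots, and a proper parabolic subsystem has at most 15. So $A$ has at least 45, of which at most 15 vanish at $a$.
- In $H_3$, the set $A$ has at least 10 positive roots, of which at most 5 vanish at $a$. The claim could fail only if $L$ and $R\cap a^\perp$ were disjoint subsystems of type $I_2(5)$. But any two fivefold axes of the icosahedron lie in a common mirror, so any two such subsystems share a root.

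Hence $N_A(a;0)>|A|/4$ for $a\ne0$, and (b) holds when $x',y'\ne0$.

Suppose instead that $x'=0$; the case $y'=0$ is symmetric. Put $\ell(z)=\max_{\alpha\in R}\alpha(z)$. For $(x,y,z)\in S$, apply (3) with $O=R$, $s=|x|$ and $t=\pm\ell(y)$. This gives $|\ell(z)-\ell(y)|\le|x|$. So (a) holds with
$$Z=\bigcup_{\alpha\in R}\{z:\alpha(z)=\ell(y')\},$$
a union of at most $|R|\le|W|$ hyperplanes. ∎

Now fix $M=M_0$, so that $M>4\gamma+n$. Put $\delta=\min(1,\kappa)$ and $S(x,y)=\{z:(x,y,z)\in S\}$.

**Lemma 7.** *Let $0<\varepsilon\le1$. Suppose that none of the numbers $|\alpha(x)|,|\alpha(y)|$, $\alpha\in R$, lies in $(\varepsilon,1/\varepsilon)$. Then*
$$\int_{S(x,y)}|K_M(x,y,z)|\,dm(z)\le C\varepsilon^\delta,$$
*with $C$ independent of $x,y,\varepsilon$. If all these numbers are at least $1/\varepsilon$, the same bound holds for the integral over $\mathfrak a$.*

*Proof.* For any Borel set $\mathcal Y\subset\mathfrak a$, Proposition 2 gives
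$$\int_{\mathcal Y}|K_M(x,y,z)|\,dm(z)\le C\sum_L\iiint\theta_L\,p_M(x,\xi)p_M(y,\eta)\Big(\int_{\mathcal Y}p_M(z,\zeta)\,dz\Big)d|\mu^L_{\xi,\eta}|(\zeta)\,d\xi\,d\eta. \tag{15}$$
By Lemma 3(i) and the inductive bound, this is at most a constant. We may therefore assume that $\varepsilon$ is smaller than a constant depending only on $R$.

Let $x'$ be the orthogonal projection of $x$ onto the intersection of the hyperplanes $\alpha^\perp$ for which $|\alpha(x)|\le\varepsilon$. Define $y'$ in the same way. Since $R$ has finitely many subsets,
$$|x-x'|+|y-y'|\le C_1\varepsilon,\qquad C_1=C_1(R).$$
For small $\varepsilon$, every nonzero $|\alpha(x')|$ or $|\alpha(y')|$ is thus at least $1/(2\varepsilon)$. Apply Proposition 6 to $x',y'$.

In case (a), $S(x,y)$ lies in at most $|W|$ slabs of width $2C_1\varepsilon$. Hence
$$\int_{S(x,y)}p_M(z,\zeta)\,dz\le C\varepsilon$$
uniformly in $\zeta$. By Lemma 3(i), the right side of (15) with $\mathcal Y=S(x,y)$ is at most $C\varepsilon$.

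In case (b), let $(\xi,\eta,\zeta)\in S_L$. Choose $a\in Wx'$ nearest to $\xi$ and $b\in Wy'$ nearest to $\eta$. Lemma 3(ii), with $r=1/(2\varepsilon)$, gives
$$\theta_L(\xi,\eta,\zeta)\le C\varepsilon^\kappa(1+d(x,\xi))^{3\gamma}(1+d(y,\eta))^{3\gamma}.$$
Since $M>4\gamma+n$, the right side of (15) is at most $C\varepsilon^\kappa$, even for $\mathcal Y=\mathfrak a$.

Under the last assumption of the lemma, $x'=x$ and $y'=y$ are regular, so case (b) applies. ∎

*Completion of the proof of Theorem A.* First let $x,y$ be regular. For $j\in\mathbb Z$, put
$$g_j(z)=2^{j(n+2\gamma)}K_M(2^jx,2^jy,2^jz).$$
We have $\sum_j\psi_M(2^{-j}\lambda)=1$ for $\lambda\ne0$, with bounded overlap. Dominated convergence in (1) gives
$$\langle\mu_{x,y},f\rangle=\sum_{j\in\mathbb Z}\int fg_j\,dm\qquad(f\in C_c^\infty(\mathfrak a)).$$

Let $\mathcal V$ be the set of numbers $|\alpha(x)|,|\alpha(y)|$, $\alpha\in R$. It consists of at most $|R|$ positive numbers. Put
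$$\varepsilon_j=\max_{s\in\mathcal V}\min\big(2^js,(2^js)^{-1}\big).$$
Lemma 7 applies to $(2^jx,2^jy)$ with $\varepsilon=\varepsilon_j$. Summing two geometric series for each $s\in\mathcal V$ gives
$$\sum_{j\in\mathbb Z}\varepsilon_j^\delta\le\frac{2|R|}{1-2^{-\delta}}. \tag{16}$$

For all sufficiently large $j$, the last part of Lemma 7 gives $\|g_j\|_{L^1(m)}\le C\varepsilon_j^\delta$. For every $j$ we have $\|g_j\|_\infty\le C2^{j(n+2\gamma)}$. Hence $g=\sum_jg_j$ converges absolutely in $L^1_{\rm loc}(m)$, and $\mu_{x,y}=g\,m$. This proves absolute continuity.

The function $g$ vanishes almost everywhere outside $S(x,y)$. Since $S$ is a cone, scaling and Lemma 7 give
$$\|\mu_{x,y}\|\le\sum_j\int_{S(x,y)}|g_j|\,dm\le C\sum_j\varepsilon_j^\delta .$$
By (16), this is bounded independently of $x$ and $y$.

Thus $|\tau_xf(y)|\le C\|f\|_\infty$ for all $f\in C_c^\infty(\mathfrak a)$ and all regular $x,y$. By continuity of (1), the same inequality holds for all $x,y$. By the Riesz representation theorem, $\mu_{x,y}$ is a measure with $\|\mu_{x,y}\|\le C$. This proves Theorem A and completes the induction. ∎

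## 7. Proof of Corollary C

For Schwartz functions, Theorem A gives $\|\tau_xf\|_\infty\le C\|f\|_\infty$. The adjoint of $\tau_x$ on $L^2(m)$ is $\tau_{-x}$, so duality gives $\|\tau_xf\|_1\le C\|f\|_1$. Interpolation with the $L^2$ contraction proves part 1 for $1\le p\le2$. Duality proves it for $2\le p\le\infty$.

The convolution is
$$f*g(x)=\int f(y)\,\tau_xg(-y)\,dm(y).$$
Since $\tau_xg(-y)=\tau_{-y}g(x)$, this kernel has $L^q$ norm at most $C\|g\|_q$ in each variable separately. Young's inequality for integral operators gives part 2.

For part 3, recall that $J_k(x,\lambda)=|W|^{-1}\sum_wE_k(wx,\lambda)$. Averaging (2) over $W$ in $x$, $y$ and $\lambda$ gives the product formula with the measure $|W|^{-2}\sum_{w,w'}\mu_{wx,w'y}$.

Dziubański and Hejna [DH] proved part 4 under the hypothesis that the translations are uniformly bounded on $L^1(m)$. Part 1 verifies that hypothesis. ∎

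## 8. Positive Sonine formulas fail in type $A$

Let $V_k$ be Dunkl's intertwining operator, and put $V_{k',k}=V_{k'}V_k^{-1}$. Positivity of $V_{k',k}$ on polynomials is equivalent to a positive Sonine formula for $E_{k'}$ in terms of $E_k$ [RV1]. Rösler and Voit conjectured in [RV1] that it holds in type $A_{n-1}$ whenever $k'>k>0$. The following counterexample is independent of the preceding sections.

**Theorem D.** *Let $R=A_{n-1}$ in $\mathbb R^n$, with $n\ge3$ and $k>0$. Suppose that*
$$\max\{(n-2)k,\ (n-1)k-1\}<k'<(n-1)k,$$
*so that in particular $k'>k$. Let $p(x)=(x_1\cdots x_n)^2$ and $x_0=(1,0,\dots,0)$. Then $V_{k',k}\,p(x_0)<0$.*

*Proof.* Near $\lambda=0$, put $u_i=(1-\lambda_i)^{-1}$ and $\Pi_s=(u_1\cdots u_n)^s$. The identity $u_i-u_l=(\lambda_i-\lambda_l)u_iu_l$ gives
$$T_{j+1}(k)(u_1\cdots u_j\Pi_s)=(s-jk)\,u_1\cdots u_{j+1}\Pi_s\qquad(0\le j<n). \tag{17}$$
Hence
$$T_1(k)\cdots T_n(k)\Pi_s=b(s)\Pi_{s+1},\qquad b(s)=\prod_{j=0}^{n-1}(s-jk).$$
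This is the Bernstein identity familiar from Riesz distributions of type $A$ [R5].

Let $F=u_1\Pi_{k'}$, and let $F_l$ be its homogeneous part of degree $l$. By (17) with multiplicity $k'$, and by symmetry, $T_j(k')F=0$ for $j\ge2$. Therefore $V_{k'}^{-1}F_l=c_l\lambda_1^l$ for some constant $c_l$. The operator $V_{k'}$ preserves values at the $W$-fixed point $(1,\dots,1)$, so $c_l=F_l(1,\dots,1)>0$. The degree $l$ part of $E_{k'}(x_0,\cdot)$ is $V_{k'}(\lambda_1^l)/l!$, which is thus a positive multiple of $F_l$.

Applying $V_{k',k}$ in $x$ to the identity $p(x)=[p(T(k))E_k(x,\cdot)](0)$ gives
$$V_{k',k}\,p(x_0)=[p(T(k))E_{k'}(x_0,\cdot)](0).$$
Since $p$ is homogeneous, this is a positive multiple of $[p(T(k))F](0)$. By (17), $F=T_1(k)\Pi_{k'}/k'$. The Dunkl operators commute, so
$$[p(T(k))F](0)=\frac{k'+2}{k'}\,b(k')\,b(k'+1).$$
In the stated range $b(k')<0<b(k'+1)$, so this number is negative. ∎
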